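\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Global well-posedness and mass concentration for the radial
two-dimensional Zakharov system with $L^2$ Schr\"odinger data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Radial solutions of the two-dimensional Zakharov system with data in
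$L^2\times H^{-1/2}\times H^{-3/2}$, the endpoint space of the local theory,
are shown to be global if their mass is less than that of the ground state.
A radial solution in this space which blows up at a finite time $T^*$
concentrates the ground state mass at the optimal scale $T^*-t$, along a
sequence of times. The proof uses an energy truncated by means of the operator
$-\Delta+n(t)$, and a local smoothing estimate whose multiplier is built from
the energy density of the wave.

\renewcommand{\thefootnote}{}
\footnotetext{{\it AMS subject classification:} 35Q55, 35L70, 35B44}
\end{abstract}

\section{Introduction}

We are concerned with the Zakharov system in the plane,
\begin{equation}\label{Z}
\left\{\begin{array}{l}
iu_t+\Delta u=nu,\\
n_{tt}-\Delta n=\Delta|u|^2,\\
(u,n,n_t)(0)=(u_0,n_0,n_1)\in H^s\times H^l\times H^{l-1},
\end{array}\right.
\end{equation}
with $u$ complex and $n$ real. The model goes back to \cite{Zak} and couples
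the envelope $u$ of a Langmuir wave to the acoustic oscillations $n$ of the
ions. Regular solutions conserve the mass $\|u\|_{L^2}^2$ and, if
$n_1\in\dot H^{-1}$, the energy
\[
\|\nabla u\|_{L^2}^2+\int n|u|^2dx
+\tfrac12\big(\|n\|_{L^2}^2+\|n_t\|_{\dot H^{-1}}^2\big).
\]
Let $Q\in H^1$ be the positive radial solution of $\Delta Q-Q+Q^3=0$.
Solutions with $(s,l)=(1,0)$ are global if $\|u_0\|_{L^2}\le\|Q\|_{L^2}$
\cite{BC,GM2}. Glangetas and Merle \cite{GM1} constructed radial self-similar
blow-up solutions with mass arbitrarily close to $\|Q\|_{L^2}^2$.

On the line, global well-posedness holds for $(s,l)=(0,-\frac12)$ \cite{CHT}.
In the plane, local well-posedness was proved for $(s,l)=(\frac12,0)$ by
Ginibre, Tsutsumi and Velo \cite{GTV} and for $(s,l)=(0,-\frac12)$ by
Bejenaru, Herr, Holmer and Tataru \cite{BHHT}. The latter also showed that the
flow map is not $C^2$ if $s<0$ or $l<-\frac12$. The global theory for
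$\|u_0\|_{L^2}<\|Q\|_{L^2}$ has stayed well above this endpoint. Fang, Pecher
and Zhong \cite{FPZ} obtained $s>\frac34$, $l=0$. This was lowered to
$s>\frac23$ by Pecher \cite{P} and to $s>\frac9{14}$ by Kishimoto \cite{Ki}.
Both also allow some $l<0$ at the price of a larger $s$. On the torus, Wang
\cite{Wa} recently reached $s>\frac12$. For the cubic Schr\"odinger equation,
the subsonic limit of (\ref{Z}), all $L^2$ data below the ground state give
global solutions. This is due to Killip, Tao and Visan \cite{KTV} in the radial
case and to Dodson \cite{Do} in general.

Our main result closes the gap between the local and the global theory for
radial data.

\begin{thm}\label{T1}
Let $(u_0,n_0,n_1)\in L^2\times H^{-1/2}\times H^{-3/2}$ be radial with
$\|u_0\|_{L^2}<\|Q\|_{L^2}$. Then the unique local solution of (\ref{Z}) given
by \cite{BHHT} is global,
\[
(u,n,n_t)\in C^0(\R,L^2\times H^{-1/2}\times H^{-3/2}),
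\]
and
\[
\|n(t)\|_{H^{-1/2}}+\|n_t(t)\|_{H^{-3/2}}\le Ce^{c|t|}.
\]
Here $C$ depends on the data and $c$ only on $\|u_0\|_{L^2}$.
\end{thm}

For arbitrary mass we prove

\begin{thm}\label{T2}
Let $(u_0,n_0,n_1)\in L^2\times H^{-1/2}\times H^{-3/2}$ be radial, and assume
that the maximal time of existence $T^*$ is finite. Then
\[
\lim_{A\to\infty}\ \limsup_{t\uparrow T^*}
\int_{|x|\le A(T^*-t)}|u(t,x)|^2dx\ \ge\ \|Q\|_{L^2}^2 .
\]
\end{thm}

By the examples of \cite{GM1}, the constant $\|Q\|_{L^2}$ cannot be increased
in either theorem, and the radius in Theorem \ref{T2} cannot be replaced by
$o(T^*-t)$. Mass concentration was known in the energy space \cite{GM2} and for
$l=0$ and $s$ close to $1$; see \cite{FZ} (radial data, $s>\frac{16}{17}$) and
\cite{ZF}. We do not treat nonradial data, nor global existence for
$\|u_0\|_{L^2}=\|Q\|_{L^2}$.

The papers \cite{FPZ,P,Ki,Wa} use the I-method of \cite{CKSTT}. The energy is
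truncated at a frequency $N$ and corrected by finitely many multilinear terms,
and its increments are added up over many short time intervals. We also
truncate the energy, including its wave part as in \cite{P}, but we change the
argument in two ways.

First, the Schr\"odinger part of our modified energy $E_N$ is
$(f_N(\cH)u,u)$, where
\[
\cH=\cH(t)=-\Delta+n(t)
\]
and $f_N(\tau)=\tau$ for $\tau\le N^2$. The refined energy of \cite{FPZ} is
the expansion to first order in $n$ of a functional of this type. Since
$iu_t=\cH u$, the quantity $(f_N(\cH)u,u)$ changes only through $n_t$. At
frequency $N$ sound is slower than Schr\"odinger waves by a factor $N$, so this
is an adiabatic invariant, of the kind used for linear equations in
\cite{Ka,Ne}. The natural size of $E_N$ is $N^2$, and every datum in the
endpoint space satisfies $E_N(0)=o(N^2)$. We show that $E_N$ changes by at most
$O(TN^2)+o(N^2)$ in time $T$. This gives a time step which depends on the mass
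alone.

Second, we do not sum over short intervals. We prove a local smoothing estimate
for the high energy part of $u$ on time intervals of length one. The potential
$n$ has no useful sign or smoothness, and it is not of short range. We therefore
adapt the Morawetz multiplier to it, as is done for stationary resolvent bounds
(see e.g.\ \cite{DS}). The weight is the wave energy outside the circle of
radius $|x|$, and its time derivative is controlled by the energy flux. In this
respect the argument resembles the bilinear virial identities of \cite{PV}.
Radial symmetry is essential in this step, because nonradial potentials of
arbitrarily small $L^2(\R^2)$ norm can have the embedded eigenvalue $1$
\cite{IJ,FS}.

Section 2 contains the local theory, the rescaling and estimates for functions
of $\cH$. Local smoothing is proved in Section 3, the modified energy is
estimated in Section 4, and the theorems are deduced in Section 5.

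Our notation is as follows. The norm and scalar product of $L^2(\R^2)$ are
$\|\cdot\|$ and $(F,G)=\int F\overline G$. We put $D=-i\nabla$ and
$\jb{\xi}=(1+|\xi|^2)^{1/2}$. The letters $M,N$ denote dyadic numbers. Vector
fields $g(|x|)x$ are also called radial. A function of $x$ is called smooth if
it belongs to every $H^k$; we use this convention for solutions and potentials,
but not for weights. Constants in $\lesssim$ may depend on an upper bound for
the mass and on finitely many derivatives of the functions applied to $\cH$.
They never depend on $M$, $N$ or the parameter $\beta$ below. We fix
$\chi\in C^\infty(\R,[0,1])$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on
$[2,\infty)$.

For $\tau\ge-\frac12$ put $\lambda=(1+\tau)^{-1}$. A function of $\tau$, or of
$(\tau,\tau')$, is called \emph{regular} if it is a $C^\infty$ function of
$\lambda\in[0,2]$, respectively of $(\lambda,\lambda')\in[0,2]^2$. We need the
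following standard facts; see \cite{CGT} for the first and \cite{BS} for the
others.

\begin{prop}\label{facts}
Let $n$ and $W$ be real and smooth, and assume $\cH=-\Delta+n\ge-\frac12$.
\begin{enumerate}
\item The support of $\cos(s\sqrt{\cH+1})g$ lies within distance $|s|$ of the
support of $g$.
\item If $b(\tau,\tau')=\sum_k\phi_k(\tau)\psi_k(\tau')$ with
$\sum_k\|\phi_k\|_\infty\|\psi_k\|_\infty<\infty$, then the operator
\[
b\{W\}:=\sum_k\phi_k(\cH)\,W\,\psi_k(\cH)
\]
does not depend on the chosen expansion of $b$.
\item If $\phi$ is regular, the derivative of $\phi(\cH)$ with respect to $n$
in the direction $W$ is $\phi^{[1]}\{W\}$, where
$\phi^{[1]}(\tau,\tau')=\frac{\phi(\tau)-\phi(\tau')}{\tau-\tau'}$.
\end{enumerate}
\end{prop}

A regular $b$ can be extended periodically in $(\lambda,\lambda')$ and expanded
in a Fourier series. This gives an expansion as in 2.\ in which every $C^j$
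norm of the factors, as functions of $\lambda$ and $\lambda'$, decays rapidly
in $k$. It will therefore always suffice to estimate a single product.

We shall also use the sharp Gagliardo--Nirenberg inequality \cite{We}
\begin{equation}\label{GN}
\|g\|_{L^4}^4\le 2\|Q\|^{-2}\|g\|^2\|\nabla g\|^2
\end{equation}
and the dual form of the radial Sobolev inequality \cite{St},
\begin{equation}\label{Str}
\|G\|_{H^{-1}}\lesssim\||x|^{-1/2}G\|_{L^1}\qquad(G\mbox{ radial}).
\end{equation}

\section{Local existence and preliminary estimates}

Put $n_+=n+i\jb{D}^{-1}n_t$, so that
$\|n_+\|_{H^{-1/2}}^2=\|n\|_{H^{-1/2}}^2+\|n_t\|_{H^{-3/2}}^2$.

\begin{prop}[{\cite[Theorem 1.1]{BHHT}}]\label{LWP}
For data $(u,n_+)(0)$ in a bounded subset of $L^2\times H^{-1/2}$, the system
(\ref{Z}) has a solution $(u,n_+)\in C^0([0,T],L^2\times H^{-1/2})$, where
$T>0$ depends only on this set. It is unique in the Bourgain space
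$X^S_{0,\frac12,1}(T)\times X^{W+}_{-\frac12,\frac12,1}(T)$ of \cite{BHHT}, and
it depends locally Lipschitz continuously on the data.
\end{prop}

The solution is obtained in \cite{BHHT} by contraction, from an integral
equation with bounded linear and bilinear terms. The flow map is therefore
$C^\infty$. It commutes with translations and rotations, so smooth data give
smooth solutions and radial data give radial solutions. On a compact part of
its interval of existence, a radial solution is thus a limit of smooth radial
solutions in $C^0(L^2\times H^{-1/2})$. In particular the mass is conserved,
and
\begin{equation}\label{alt}
T^*<\infty\quad\Longrightarrow\quad
\|n_+(t)\|_{H^{-1/2}}\to\infty\quad(t\uparrow T^*).
\end{equation}

We truncate the wave at frequency $N^2$, using
\[
I_N=\jb{D/N^2}^{-1/2}.
\]
Since $N^{-1}I_N=(N^4-\Delta)^{-1/4}$, every $n_+\in H^{-1/2}$ satisfies
\begin{equation}\label{mono}
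\|n_+\|_{H^{-1/2}}\le\|I_Nn_+\|,\qquad
N^{-1}\|I_Nn_+\|\mbox{ decreases to }0\mbox{ as }N\to\infty .
\end{equation}
The embedding $W^{1,4/3}\subset H^{1/2}$ gives
\begin{equation}\label{form}
\Big|\int n|g|^2\Big|\lesssim\|n\|_{H^{-1/2}}\|g\|^{1/2}\|g\|_{H^1}^{3/2}.
\end{equation}
Hence the form sum $\cH=-\Delta+n$ is self-adjoint and bounded below for real
$n\in H^{-1/2}$, and its resolvent depends continuously on $n$ in operator
norm.

To work \emph{at scale $M$} means to replace $u$ and $n$ by
$M^{-1}u(t/M^2,x/M)$ and $M^{-2}n(t/M^2,x/M)$, which we again call $u$ and $n$.
The mass is unchanged and $\cH/M^2$ becomes $\cH$. With
\[
\beta=1/M,\qquad\partial_0=\beta^{-1}\partial_t,\qquad
\partial=(\partial_0,\nabla),\qquad\Box=\partial_0^2-\Delta
\]
the system reads
\begin{equation}\label{Zb}
iu_t=\cH u,\qquad\Box n=\Delta|u|^2 .
\end{equation}
A time interval of length $T$ becomes an interval $J$ of length $T\beta^{-2}$.
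The operator $I_N$ becomes $\jb{\gamma D}^{-1/2}$ with $\gamma=M/N^2$, and
\begin{equation}\label{scal}
\|\jb{\gamma D}^{-1/2}n\|^2
+\|\jb{\gamma D}^{-1/2}(\beta^2-\Delta)^{-1/2}\partial_0n\|^2
=M^{-2}\|I_Nn_+\|^2 ,
\end{equation}
where the right-hand side is taken in the original variables. We introduce the
norms
\[
\|F\|_{Y^s}=\|\jb D^s\jb{\beta D}^{-1/2}F\|,\qquad
\|F\|_{(Y^s)'}=\|\jb D^{-s}\jb{\beta D}^{1/2}F\| .
\]
By (\ref{scal}) with $N=M$, the bound $\|I_Mn_+\|\le\eps_0M$ implies that at
scale $M$
\begin{equation}\label{small}
\|n\|_{Y^0}\le\eps_0,\qquad\|\partial n\|_{Y^{-1}}\le\eps_0 .
\end{equation}
Uniformly in $\beta\le1$ we have $H^s\subset Y^s\subset H^{s-1/2}$, hence
$Y^2\subset L^\infty$. Comparing symbols, we also find $Y^{-1}\subset(Y^2)'$
and
\begin{equation}\label{high}
\|m(D)F\|_{(Y^2)'}\lesssim\beta\|F\|_{Y^{-1}}
\qquad\mbox{if }|m(\xi)|\lesssim\min(1,\beta|\xi|).
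\end{equation}

Fix a real radial $\zeta\in C_0^\infty(B(0,1))$ with $\|\zeta\|=1$, and put
\[
\zeta_y=\zeta(\cdot-y),\qquad[F]_y=\|\zeta_yF\|_{Y^2},\qquad
[F]_\infty=\sup_y\,[F]_y .
\]
Note that $\int\zeta_y^2\,dy=1$.

\begin{lem}\label{spaces}
For $a,b\le2$ with $a+b\ge1$, and for $s=1,2$,
\begin{equation}\label{prod}
\|FG\|_{Y^{a+b-2}}\lesssim\|F\|_{Y^a}\|G\|_{Y^b},\qquad
\|FG\|_{Y^s}\lesssim[F]_\infty\|G\|_{Y^s}.
\end{equation}
Let $X$ be one of $H^s$, $Y^s$, $(Y^s)'$ with $|s|\le2$. Then
$\int\|\zeta_yF\|_X^2dy\sim\|F\|_X^2$, and for radial $F$
\begin{equation}\label{rad}
\|\zeta_yF\|_X\lesssim\jb y^{-1/2}\|F\|_X,\qquad
\sup_y\|\zeta_yF\|_X^2\lesssim\int\jb y^{-1}\|\zeta_yF\|_X^2dy .
\end{equation}
If $W$ is radial and $G$ is supported in $B(y,1)$, then
\begin{equation}\label{pair}
\Big|\int WG\Big|\lesssim\jb y^{-1/2}\|W\|_{(Y^2)'}\|G\|_{Y^2}.
\end{equation}
\end{lem}

\begin{proof}
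By duality, the first product estimate concerns an integral over
$\xi_1+\xi_2+\xi_3=0$ of three $L^2$ functions, divided by
\[
\jb{\xi_1}^a\jb{\xi_2}^b\jb{\xi_3}^{2-a-b}
\jb{\beta\xi_1}^{-1/2}\jb{\beta\xi_2}^{-1/2}\jb{\beta\xi_3}^{1/2}.
\]
Let $\xi_j$ be the smallest frequency, so that the other two are comparable.
Then this weight is
$\gtrsim\jb{\xi_j}^2\jb{\beta\xi_j}^{-1/2}\ge\jb{\xi_j}^{3/2}$. For $j=1,2$ this
uses $a,b\le2$, and for $j=3$ it uses that $\jb\xi^{a+b}\jb{\beta\xi}^{-1}$ is
nondecreasing in $|\xi|$. As $\jb\xi^{-3/2}\in L^2(\R^2)$, Cauchy--Schwarz gives
the estimate.

The symbol $m$ of the norm of $X$ satisfies
$m(\xi)\lesssim m(\xi')\jb{\xi-\xi'}^3$. Therefore multiplication by a function
$g$ has norm $\lesssim\|\jb\xi^3\hat g\|_{L^1}$ on $X$. Moreover, Plancherel's
theorem in $y$ gives
\[
\int\|\zeta_yF\|_X^2dy
=c\iint m(\xi)^2|\hat\zeta(\xi-\xi')|^2|\hat F(\xi')|^2d\xi\,d\xi'
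\sim\|F\|_X^2 .
\]
The same holds for $\zeta^2$. Thus
$\|FG\|_{Y^s}^2\sim\int\|\zeta_yF\,\zeta_yG\|_{Y^s}^2dy$, and the second product
estimate follows from the first.

Writing $\zeta_yF=\int\zeta_y\zeta_{y'}\cdot\zeta_{y'}F\,dy'$ we get
$\|\zeta_yF\|_X^2\lesssim\int_{B(y,2)}\|\zeta_{y'}F\|_X^2dy'$. For radial $F$ the
integrand is radial, and every radial $g\ge0$ satisfies
\begin{equation}\label{ann}
\int_{B(y,2)}g\,dx\lesssim\jb y^{-1}\int_{||x|-|y||\le2}g\,dx .
\end{equation}
This proves (\ref{rad}). Finally, (\ref{pair}) follows from (\ref{rad}) and
$\int WG=\int_{B(y,2)}\big(\int\zeta_{y'}W\,\zeta_{y'}G\big)dy'$.
\end{proof}

Let $\cS$ be the class of functions $\phi(\tau)=\lambda F(\lambda)$ with
$F\in C^\infty([0,2])$. Let $\cS_+$ and $\cS_c$ consist of those $\phi\in\cS$
which are supported in $[\frac18,\infty)$ and in $[\frac1{16},16]$,
respectively. Since
\begin{equation}\label{tt}
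\frac1{\tau-\tau'}=\frac{\lambda\lambda'}{\lambda'-\lambda},
\end{equation}
the divided difference of a regular function has an expansion with both factors
in $\cS$. We call a weight $\omega>0$ \emph{temperate} if
$\omega(x)\le2\jb{x-y}^2\omega(y)$ for all $x,y$. Then $1/\omega$ is temperate
as well, and $\|\omega F\|^2+\|\omega\nabla F\|^2\lesssim\int\omega(y)^2[F]_y^2dy$.

\begin{lem}\label{calc}
Let $n$ be real, smooth and radial with $\|n\|_{Y^0}\le\eps_0$, where $\eps_0$
is a small absolute constant. Then $\cH\ge-\frac12$, and the following holds for
$\phi\in\cS$ and temperate $\omega$.
\begin{enumerate}
\item We have
\begin{equation}\label{c1}
\int\omega(y)^2[\phi(\cH)g]_y^2\,dy\lesssim\|\omega g\|^2,\qquad
[\phi(\cH)g]_\infty\lesssim\|g\|_{L^\infty}.
\end{equation}
In particular $\|\phi(\cH)g\|_{Y^2}\lesssim\|g\|$, and
$[\phi(\cH)g]_\infty\lesssim\||x|^{-1/2}g\|$ for radial $g$.
\item If $\omega$ is bounded and $U$ lies in the spectral subspace of $\cH$ for
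$[\frac1{16},16]$, then, with an absolute constant,
\begin{equation}\label{c2}
\|\omega U\|^2+\int\omega(y)^2[U]_y^2\,dy\le C\|\omega\nabla U\|^2 .
\end{equation}
\item For real, smooth and radial $W$,
\begin{equation}\label{c3}
\|\jb x^{1/2}\phi^{[1]}\{W\}g\|\lesssim\|W\|_{(Y^2)'}\|g\|,\qquad
\|\phi^{[1]}\{W\}g\|_{Y^1}\lesssim\|W\|_{Y^{-1}}\|g\| .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{form}), $\cH+1\ge\frac12(1-\Delta)$. By (\ref{prod}) and a Neumann
series, $R=(\cH+1)^{-1}$ is bounded from $Y^{s-2}$ to $Y^s$ for $s=1,2$.

1. For $v\in H^2$ we have
\[
\zeta_yv=R\big(\zeta_y(\cH+1)v-2\nabla\zeta_y\cdot\nabla v-v\Delta\zeta_y\big).
\]
Let $\tilde\zeta$ be a real cutoff to $B(y,2)$ which equals $1$ on $B(y,1)$. The
identity
$(\cH\tilde\zeta v,\tilde\zeta v)=\re(\cH v,\tilde\zeta^2v)+\|v\nabla\tilde\zeta\|^2$
controls $\nabla v$ on $B(y,1)$. Hence
\begin{equation}\label{ell}
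[v]_y\lesssim\|v\|_{L^2(B(y,2))}+\|(\cH+1)v\|_{L^2(B(y,2))}.
\end{equation}
For $v=\phi(\cH)g$, both functions on the right have the form $F(R)g$ with
$F\in C^\infty([0,2])$. Choose an even $k\in C^\infty(\R)$ with
$k(s)=F(s^{-2})-F(0)$ for $s^2\ge\frac12$. Then $k$ and all its derivatives are
integrable, so $\hat k$ decays rapidly, and
\[
F(R)=F(0)+c\int\hat k(s)\cos(s\sqrt{\cH+1})\,ds .
\]
By Proposition \ref{facts},
\[
\|F(R)g\|_{L^2(B(y,2))}\lesssim\int\jb s^{-7}\|g\|_{L^2(B(y,2+|s|))}ds
\lesssim\|\jb{\cdot-y}^{-5}g\| .
\]
Together with (\ref{ell}) this gives (\ref{c1}). The two special cases follow by
taking $\omega=1$, and $\omega=\jb x^{-1/2}$ together with (\ref{rad}).

2. Fix real $\phi_1,\phi_2\in\cS$ which equal $1$ and $1/\tau$, respectively, on
$[\frac1{16},16]$. From $U=\phi_1(\cH)U$ we get
$\int\omega^2[U]_y^2dy\le C\|\omega U\|^2$. The function
$G=\phi_2(\cH)(\omega^2U)$ satisfies
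$\int\omega^{-2}[G]_y^2dy\le C\|\omega U\|^2$. Hence
\[
\|\omega U\|^2=(\cH U,G)=(\nabla U,\nabla G)+\int(n\zeta_yU,\zeta_yG)\,dy
\le C\|\omega\nabla U\|\,\|\omega U\|+C\eps_0\|\omega U\|^2 ,
\]
and the last term can be absorbed.

3. For $\psi_1,\psi_2\in\cS$, the estimates (\ref{pair}), (\ref{prod}) and
(\ref{c1}) give
\begin{align*}
|(W\psi_1(\cH)g_1,\psi_2(\cH)g_2)|
&\lesssim\|W\|_{(Y^2)'}\int\jb y^{-1/2}[\psi_1(\cH)g_1]_y[\psi_2(\cH)g_2]_y\,dy\\
&\lesssim\|W\|_{(Y^2)'}\|g_1\|\,\|\jb x^{-1/2}g_2\| .
\end{align*}
This proves the first bound in (\ref{c3}), even for every regular $\phi$. For
the second we write $\phi(\cH)=R\psi(\cH)$ with $\psi$ regular, so that
\[
\phi^{[1]}\{W\}=-RW\phi(\cH)+R\,\psi^{[1]}\{W\}.
\]
For the first term we use $Y^{-1}\cdot Y^2\subset Y^{-1}$, and for the second
the bound just proved.
\end{proof}

\section{Local smoothing}

The next estimate holds on time intervals of length one in the original
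variables. The auxiliary wave $z$ will be chosen in Section 4.

\begin{prop}\label{LS}
There are absolute constants $\eps_0,\beta_0>0$ with the following property. Let
$\beta\le\beta_0$, and let $(u,n)$ be a smooth radial solution of (\ref{Zb})
which satisfies (\ref{small}) on an interval $J$ with $|J|\le\beta^{-2}$. Let
$z(t,x)$ be real, smooth and radial, with
\begin{equation}\label{adm}
\|\partial z\|_{Y^{-1}}\le\eps_0,\qquad
\|\partial z\|_{Y^{-1}}\|\jb D^{-2}\Box z\|_{L^1}\lesssim1\qquad\mbox{on }J.
\end{equation}
Then for $\phi,\psi\in\cS_c$
\begin{align}
\int_J\int\jb y^{-1}[\phi(\cH)u]_y^2\,dy\,dt&\lesssim\beta^{-1/8},\label{LS1}\\
\int_J\big|\big((\partial_0z)\,\psi(\cH)u,\phi(\cH)u\big)\big|\,dt
&\lesssim\beta^{-1/8}.\label{LS2}
\end{align}
\end{prop}

\begin{proof}
Put $\eta=\frac1{32}$. We use two large parameters $\ell$ and $K$. In this proof
$C$ and $C_k$ denote constants independent of $\ell$, $K$, $\phi$ and the mass,
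whereas $C'$ and $\lesssim$ may depend on them. Since
$\|\jb D^{-2}\Delta|u|^2\|_{L^1}\le2\|u\|^2$, the function $n$ also satisfies
(\ref{adm}).

\medskip\noindent
{\bf Step 1. The multiplier.}
Let $P$ be convolution with $\beta^{-2}\zeta^2(x/\beta)$. For $q\in\{n,z\}$ put
$\tilde q=P\jb D^{-2}q$, and let
\[
e=\tfrac12|\partial\tilde n|^2+\tfrac12|\partial\tilde z|^2,
\qquad\mbox{so that}\quad\int e\,dx\le C\eps_0^2 .
\]
With $\theta(p)=\int_p^\infty\jb s^{-2}ds$ we define, for $\sigma\ge\ell$,
\begin{gather*}
h(\sigma)=\Big(\frac\sigma{\sigma+\beta^{-2}}\Big)^\eta,\qquad
\Phi(t,\sigma)=K\int\theta\Big(\frac{\sigma-|x'|}\ell\Big)e(t,x')\,dx',\\
\Psi=-\partial_\sigma\Phi
=\frac K\ell\int\Big\langle\frac{\sigma-|x'|}\ell\Big\rangle^{-2}e(t,x')\,dx'.
\end{gather*}
We require $K\eps_0^2$ to be so small that $\Phi\le\frac12$ and $\Psi\le1/\ell$.
Note that $\beta^{2\eta}\lesssim h\le1$. We regard these as functions of $x$ by
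putting $\sigma=(\ell^2+r^2)^{1/2}$ with $r=|x|$, and we set
\[
\alpha=h(1-\Phi),\qquad a=\alpha\,\frac x\sigma,\qquad
\omega^2=h\Big(\frac1\sigma+\Psi\Big).
\]
Between two points $x$ and $y$, each of $h$ and $1/\sigma$ changes at most by a
factor $\sqrt2\jb{x-y}$, and $\Psi$ at most by a factor $2\jb{x-y}^2$. Thus
$\omega$ is temperate. Moreover $\omega^2\le2h$, and since $\sigma\le\ell\jb x$,
\begin{equation}\label{hw}
h\sigma^{-1/2}\le\omega,\qquad h\jb x^{-1/2}\le\ell^{1/2}\omega .
\end{equation}
We have $|\partial_\sigma^kh|\le C_k\sigma^{-k}h$ and
$|\partial_\sigma^k\Psi|\le C_k\ell^{-k}\Psi$. Hence
$|\partial_\sigma^k\alpha|\le C_k\ell^{1-k}\omega^2$ for $k\ge1$. Using also
$\alpha\le\sigma\omega^2$ and $|\nabla^k\sigma|\le C_k\sigma^{1-k}$, we get
\begin{equation}\label{ader}
|a|\le h,\qquad|\nabla^ka|\le C_k\ell^{1-k}\omega^2\le2C_kh\qquad(k\ge1).
\end{equation}
The radial component of $a$ has the derivative
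\[
a':=\partial_r\Big(\frac{\alpha r}\sigma\Big)
=\frac{\ell^2}{\sigma^2}\,\frac\alpha\sigma
+\frac{r^2}{\sigma^2}\,\partial_\sigma\alpha ,
\]
where both terms are nonnegative. For $r\le\ell$ the first term is at least
$h/(4\sigma)\ge\omega^2/12$, because $\Psi\le2/\sigma$ there. For $r\ge\ell$ we
use $\partial_\sigma h\ge\eta(h/\sigma-\beta^2)$, which gives
$\partial_\sigma\alpha\ge\frac\eta2\omega^2-\beta^2$. In both cases
\begin{equation}\label{apos}
a'\ge\tfrac\eta4\,\omega^2-\beta^2 .
\end{equation}

\medskip\noindent
{\bf Step 2. The weight controls the potential.}
We claim that for $q\in\{n,z\}$ and $G$ supported in $B(y,1)$
\begin{equation}\label{key}
h(y)\Big|\int(\partial q)\,G\Big|
\le C\big(\ell K^{-1/2}\omega(y)^2+\ell^{1/2}\beta\,\omega(y)\big)\|G\|_{Y^2}.
\end{equation}
Indeed,
\[
\int(\partial q)\,G=\int(\partial\tilde q)\,P(1-\Delta)G
+\int\big((1-P^2)\partial q\big)\,G .
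\]
By (\ref{pair}), (\ref{high}) and (\ref{hw}), the last integral gives the second
term in (\ref{key}). The function $P(1-\Delta)G$ is supported in $B(y,2)$, and
its $L^2$ norm is at most $C\|G\|_{Y^2}$. By (\ref{ann}) and the definition of
$\Psi$,
\[
\int_{B(y,2)}e\,dx\le\frac{C\ell\,\Psi(y)}{K\jb y}
\le\frac{C\ell^2}K\,\frac{\Psi(y)}{\sigma(y)}.
\]
Since $h(\Psi/\sigma)^{1/2}\le\omega^2$, the claim follows.

\medskip\noindent
{\bf Step 3. The time derivative of the multiplier.}
The energy identity is
\[
e_t=\beta\sum_{q\in\{n,z\}}\big(\dv(\partial_0\tilde q\,\nabla\tilde q)
+\partial_0\tilde q\;\Box\tilde q\big).
\]
After an integration by parts, the divergence terms contribute at most
$\beta\Psi$ to $|\Phi_t|$. By (\ref{rad}) with $X=H^{1+\eta}$,
\[
\|\jb x^{1/2}\partial_0\tilde q\|_{L^\infty}
\lesssim\|\partial_0\tilde q\|_{H^{1+\eta}}
\lesssim\beta^{-\eta}\|\partial q\|_{Y^{-1}}.
\]
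Also $\theta((\sigma-|x'|)/\ell)\jb{x'}^{-1/2}\lesssim\sigma^{-1/2}$. This is
clear for $|x'|\ge\sigma/2$, and otherwise the first factor is at most
$2\ell/\sigma$. By (\ref{adm}), the source terms therefore contribute
$\lesssim\beta^{1-\eta}\sigma^{-1/2}$. Thus
\begin{equation}\label{at}
|a_t|\le h|\Phi_t|\le\beta\omega^2+C'\beta^{1-\eta}\omega .
\end{equation}

\medskip\noindent
{\bf Step 4. The Morawetz identity.}
The function $U=\phi(\cH)u$ is radial, with $\|U\|_{Y^2}\lesssim1$. It solves
\[
U_t=-i\cH U+F,\qquad F=\phi^{[1]}\{n_t\}u .
\]
By (\ref{c3}) and (\ref{small}), $\|\jb x^{1/2}F\|\lesssim\beta$. The quantity
$\cM=\int a\cdot\im(\overline U\nabla U)\,dx$ is $O(1)$, and
\begin{align*}
\frac{d\cM}{dt}={}&2\int a'|\nabla U|^2-\frac12\int(\Delta\dv a)|U|^2
-\int a\cdot\nabla n\,|U|^2\\
&+\int a_t\cdot\im(\overline U\nabla U)
+\im\int\overline F\,(2a\cdot\nabla U+U\dv a).
\end{align*}
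Put $\cD=\|\omega\nabla U\|^2$. We estimate the five terms, using (\ref{c2})
throughout.

By (\ref{apos}) the first is at least $\frac\eta2\cD-C'\beta^2$. By
(\ref{ader}) the second is bounded by $C\ell^{-2}\cD$. In the third we write
$|U|^2=\int|\zeta_yU|^2dy$ and apply (\ref{key}) to $G=a|\zeta_yU|^2$. Here
$\|G\|_{Y^2}\le Ch(y)[U]_y^2$ by (\ref{ader}) and (\ref{prod}), so the third term
is bounded by
\[
C\int\big(\ell K^{-1/2}\omega^2+\ell^{1/2}\beta\omega\big)[U]_y^2\,dy
\le C\ell K^{-1/2}\cD+C'\beta\cD^{1/2}.
\]
By (\ref{at}) the fourth is bounded by $C\beta\cD+C'\beta^{1-\eta}\cD^{1/2}$. By
(\ref{ader}) and (\ref{hw}) the fifth is bounded by $C'\beta\cD^{1/2}$.
Altogether,
\[
\frac{d\cM}{dt}\ge
\Big(\frac\eta2-C\ell^{-2}-C\ell K^{-1/2}-C\beta\Big)\cD
-C'\big(\beta^{1-\eta}\cD^{1/2}+\beta^2\big).
\]
We choose first $\ell$ large, then $K$ large, and finally $\eps_0$ and $\beta_0$
small. Then $d\cM/dt\ge\frac\eta8\cD-C'\beta^{2-2\eta}$, and integration over $J$
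gives
\begin{equation}\label{Mor}
\int_J\int\omega^2[U]_y^2\,dy\,dt\lesssim\int_J\cD\,dt\lesssim\beta^{-2\eta}.
\end{equation}
As $\omega(y)^2\gtrsim\beta^{2\eta}\jb y^{-1}$ and $4\eta=\frac18$, this proves
(\ref{LS1}). By (\ref{key}) with $q=z$, the integrand in (\ref{LS2}) is
\[
\lesssim\beta^{-2\eta}\int(\omega^2+\beta^2)[\psi(\cH)u]_y[\phi(\cH)u]_y\,dy .
\]
So (\ref{LS2}) follows from (\ref{Mor}) and Cauchy--Schwarz.
\end{proof}

From now on $\eps_0<1$ and $\beta_0$ are fixed.

\begin{cor}\label{cor}
Let a smooth radial solution of (\ref{Z}) satisfy
$\|I_{N_0}n_+\|\le\eps_0N_0$ on an interval of length at most $1$, where
$N_0\ge1/\beta_0$. Then the following holds at every scale $M\ge N_0$.
\begin{enumerate}
\item There is a function $\mu(t)$ with $\|\mu\|_{L^2(J)}\lesssim\beta^{-1/16}$
such that
\[
[\phi(\cH)u]_\infty\lesssim N_0/M+\mu\quad(\phi\in\cS),\qquad
[\phi(\cH)u]_\infty\lesssim\mu\quad(\phi\in\cS_+).
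\]
\item We have $|u|^2=\rho_1+\rho_2$ with
$\|\rho_1\|_{L^\infty_tL^2_x}\lesssim N_0/M$ and
$\|\rho_2\|_{L^2_tH^{-1/2}_x}\lesssim\beta^{-1/16}$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{mono}), the bounds (\ref{small}) hold at every scale $M'\ge N_0$. In
the original variables we write
\[
u=u_{\rm lo}+\sum_{M'\ge N_0}u_{M'},\qquad
u_{\rm lo}=\chi(16\cH/N_0^2)u,\qquad u_{M'}=\phi_0(\cH/M'^2)u,
\]
where $\phi_0(\tau)=\chi(4\tau)-\chi(16\tau)$ belongs to $\cS_c$. At scale $N_0$
we have $\|u_{\rm lo}\|_{L^\infty}\lesssim1$. At scale $M'$, (\ref{LS1}) with
$z=0$ and (\ref{rad}) bound $\|u_{M'}\|_{L^2_tL^\infty_x}$ and
$\||x|^{-1/2}u_{M'}\|_{L^2_{t,x}}$ by a multiple of $M'^{1/16}$. At scale $M$
these estimates read
\[
\|u_{\rm lo}\|_{L^\infty_{t,x}}\lesssim\frac{N_0}M,\qquad
\|u_{M'}\|_{L^2_tL^\infty_x}\lesssim M'^{\frac1{16}},\qquad
\||x|^{-\frac12}u_{M'}\|_{L^2_{t,x}}
\lesssim\Big(\frac M{M'}\Big)^{\frac12}M'^{\frac1{16}}.
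\]
Part 1 follows from Lemma \ref{calc} with
\[
\mu=\sum_{M'\le M}\|u_{M'}\|_{L^\infty}+\sum_{M'>M}\||x|^{-1/2}u_{M'}\| ,
\]
because $\phi(\cH)u_{\rm lo}=0$ for $\phi\in\cS_+$.

For part 2 take $\rho_1=\overline uu_{\rm lo}$. We have
$\|\overline uu_{M'}\|_{L^2_{t,x}}\lesssim M'^{1/16}$, and (\ref{Str}) gives
$\|\overline uu_{M'}\|_{L^2_tH^{-1}_x}\lesssim(M/M')^{1/2}M'^{1/16}$. By
interpolation,
\[
\|\overline uu_{M'}\|_{L^2_tH^{-1/2}_x}
\lesssim\min\big(1,(M/M')^{1/4}\big)M'^{1/16}.
\]
The sum over $M'$ is $\lesssim M^{1/16}$.
\end{proof}

\section{Estimates for the modified energy}

\begin{defn}
Let $f(\tau)=\tau\chi(\tau)$ and $f_N(\tau)=N^2f(\tau/N^2)$. For
$(u,n_+)\in L^2\times H^{-1/2}$ and $\cH=-\Delta+\re n_+$, the modified energy is
\[
E_N=\tfrac12\|I_Nn_+\|^2+(f_N(\cH)u,u).
\]
\end{defn}

By the remark after (\ref{form}), $E_N$ is continuous on $L^2\times H^{-1/2}$.
For fixed $(u,n_+)$, the spectral theorem and dominated convergence give
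$(f(\cH/N^2)u,u)\to0$. Together with (\ref{mono}) this shows
\begin{equation}\label{oN}
E_N=o(N^2)\qquad(N\to\infty).
\end{equation}
Put $\eps=\eps_0/2$. The two main estimates are the following.

\begin{prop}[Fixed-time lower bound]\label{low}
Given $\delta>0$ and a bound for $\|u\|$, there is $A$ such that for all
sufficiently large $N$ and all radial $(u,n_+)$ with $\|I_Nn_+\|\le\eps N$
\[
E_N\ge\frac12\|I_Nn_+\|^2\Big(1-\|Q\|^{-2}\int_{|x|\le A/N}|u|^2dx\Big)
-\delta N^2 .
\]
The required size of $N$ depends only on $\delta$ and the bound for $\|u\|$.
\end{prop}

\begin{prop}[Almost conservation law]\label{AC}
Let $N\ge N_0$, where $N_0$ exceeds an absolute constant. Let
$(u,n_+)\in C^0(L^2\times H^{-1/2})$ be a radial solution with
$\|I_{N_0}n_+\|\le\eps N_0$ on $[t_0,t_1]$, where $T=t_1-t_0\le1$. Then
\begin{align}
|E_N(t_1)-E_N(t_0)|&\le C_1\big(TN_0N+N^{15/8}\big),\label{AC1}\\
\big|\,\|I_Nn_+(t_1)\|^2-\|I_Nn_+(t_0)\|^2\big|
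&\le C_1\big(TN^3+N^{15/8}\big),\label{AC2}
\end{align}
where $C_1$ depends only on the mass.
\end{prop}

By approximation it suffices to prove both for smooth functions, with $\eps_0$
in place of $\eps$.

\medskip\noindent
{\bf Proof of Proposition \ref{low}.}
Put $\kappa=N^{-1}\|I_Nn_+\|$ and work at scale $N$. The function
$\jb{\beta D}^{-1/2}n$ has $L^2$ norm at most $\kappa$, and it differs from $n$ by
at most $\beta^{1/2}$ in $H^{-1/2}$. For $\|g\|=1$, (\ref{GN}) and (\ref{form})
therefore give
\[
(\cH g,g)\ge(1-C\beta^{1/2})\|\nabla g\|^2
-\frac{\sqrt2\,\kappa}{\|Q\|}\|\nabla g\|-C\beta^{1/2}.
\]
Hence $\cH\ge-e_0$ with $e_0=\frac12\kappa^2\|Q\|^{-2}+C\beta^{1/2}$.

For small $\nu>0$ let $\phi(\tau)=\chi(2+\tau/\nu)$. This function belongs to
$\cS$, equals $1$ for $\tau\le-\nu$ and vanishes for $\tau\ge0$. Thus
$f\ge-\nu-e_0\phi^2$ on the spectrum of $\cH$, and
\[
N^{-2}E_N\ge\tfrac12\kappa^2-e_0\|\phi(\cH)u\|^2-\nu\|u\|^2 .
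\]
Since $\phi(-\Delta)=0$, we have
$\phi(\cH)=\int_0^1\frac d{ds}\phi(-\Delta+sn)\,ds$. By (\ref{c3}), the operator
$\jb x^{1/2}\phi(\cH)$ has norm at most $C_\nu$ on $L^2$. Taking adjoints, we get
\[
\|\phi(\cH)u\|\le\|u\|_{L^2(|x|\le A)}+C_\nu A^{-1/2}\|u\| .
\]
It remains to take $\nu$ small, and then $A$ and $N$ large. \qed

\medskip\noindent
{\bf Proof of Proposition \ref{AC}.}
Write $\Lambda(b;W)=(b\{W\}u,u)$ and $V=I_N^2n$. Since $iu_t=\cH u$,
\begin{equation}\label{dS}
\frac d{dt}(f_N(\cH)u,u)=\Lambda(f_N^{[1]};n_t).
\end{equation}
The wave equation gives
\[
\frac d{dt}\,\frac12\|I_Nn_+\|^2
=\int V_t\big(n+\jb D^{-2}\Delta(n+|u|^2)\big)
=-\Lambda(1;V_t)+\int V_t\jb D^{-2}(n+|u|^2).
\]
With $\Gamma=1-f_N^{[1]}$ we obtain $E_N(t_1)-E_N(t_0)=\mathrm I+\mathrm{II}-\mathrm{III}$,
where
\begin{gather*}
\mathrm I=\int_{t_0}^{t_1}\!\!\int V_t\jb D^{-2}(n+|u|^2)\,dx\,dt,\qquad
\mathrm{II}=\int_{t_0}^{t_1}\Lambda(f_N^{[1]};n_t-V_t)\,dt,\\
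\mathrm{III}=\int_{t_0}^{t_1}\Lambda(\Gamma;V_t)\,dt .
\end{gather*}
An integral such as II or III equals $M^2$ times the corresponding integral at
scale $M$.

\medskip\noindent
\emph{Estimate of\/} I.
We have $\|n_+\|_{H^{-1/2}}\le N_0$ and
$\|\jb{\xi/N^2}^{-1}\jb\xi^{-1/2}\|_{L^2_\xi}\lesssim N$, and the Fourier
transform of $|u|^2$ is bounded. Hence
\[
|\mathrm I|\le T\sup_t\|n_t\|_{H^{-3/2}}\|I_N^2\jb D^{-1/2}(n+|u|^2)\|
\lesssim TN_0N .
\]

\medskip\noindent
\emph{Estimate of\/} II.
At scale $N$ we have $n_t-V_t=\beta(1-\jb{\beta D}^{-1})\partial_0n$, which is
$O(\beta^2)$ in $(Y^2)'$ by (\ref{high}). We expand $f^{[1]}$ with factors in
$\cS$. By (\ref{prod}) and Corollary \ref{cor},
\begin{equation}\label{II}
|\mathrm{II}|\lesssim N^2\int_J\beta^2\Big(\frac{N_0}N+\mu\Big)dt
\lesssim TN_0N+N^2\beta^{15/16}.
\end{equation}

\medskip\noindent
\emph{Decomposition of\/} III.
The symbol $\Gamma$ is real and symmetric. It vanishes for $\tau,\tau'\le N^2$
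and equals $1$ for $\tau,\tau'\ge2N^2$. With
$p_M=(1-\chi(4\tau/M^2))(1-\chi(4\tau'/M^2))$ we write
\begin{equation}\label{dec}
\Gamma=\Gamma(1-p_N)+\sum_{M\ge N}\Gamma(p_M-p_{2M}).
\end{equation}
This series may be inserted in III. Indeed, for $M\ge4N$ the remainder is
$\Lambda(p_M;V_t)=\int V_t|(1-\chi(4\cH/M^2))u|^2$, which tends to $0$ boundedly
for a smooth solution.

We treat the first term of (\ref{dec}) at scale $M=N$, and the term with index
$M$ at scale $M$. The rescaled symbols are regular. Only finitely many different
ones occur, because $\Gamma=1$ on the support of $p_M$ for $M\ge4N$. The first is
supported where $\min(\tau,\tau')\le\frac12$ and $\max(\tau,\tau')\ge1$. The
others are supported where $\frac14\le\min(\tau,\tau')\le2$, and we split them by
means of $\chi(\tau/4)\chi(\tau'/4)$. Exchanging $\tau$ and $\tau'$ in a real
symbol only conjugates $\Lambda$. We are thus left with symbols $b$ supported in
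one of the following sets:
\begin{itemize}
\item[] Case 1: $\frac14\le\tau,\tau'\le8$.
\item[] Case 2: $\tau\ge4$ and $\frac14\le\tau'\le2$.
\item[] Case 3: $\tau\ge1$ and $\tau'\le\frac12$. This occurs only for $M=N$.
\end{itemize}

At scale $M$ put
\[
\gamma=M/N^2,\qquad Z=\gamma V=\gamma\jb{\gamma D}^{-1}n,\qquad W=\partial_0Z .
\]
Then $M^2V_t=N^2W$, so $b$ contributes $N^2\int_J\Lambda(b;W)\,dt$ to III. We
claim that
\begin{equation}\label{claim}
\Big|\int_J\Lambda(b;W)\,dt\Big|\lesssim
\begin{cases}
\beta^{1/8}&\mbox{in Cases 1 and 2},\\
\beta^{1/8}+TN_0/N&\mbox{in Case 3}.
\end{cases}
\end{equation}
Summation over $M=1/\beta\ge N$ then gives
$|\mathrm{III}|\lesssim TN_0N+N^{15/8}$, and (\ref{AC1}) follows.

\medskip\noindent
\emph{Three bounds for $Z$.}
Note that $\beta\le\gamma\le1/\beta$ and $N/M=(\beta/\gamma)^{1/2}$. Since
$\|I_Nn_+\|\le N$, the identity (\ref{scal}) gives
\begin{equation}\label{Z1}
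\|\partial Z\|_{H^{-1/2}}\lesssim\Big(\frac\beta\gamma\Big)^{1/2}
\sup_\xi\frac{\gamma(\beta+|\xi|)}{\jb{\gamma\xi}^{1/2}\jb\xi^{1/2}}
\lesssim\beta^{1/2}.
\end{equation}
Next, $\jb D^{-2}\Box Z=-m(D)|u|^2$ with
$m(\xi)=|\xi|^2\jb\xi^{-2}(\gamma^{-2}+|\xi|^2)^{-1/2}$. Uniformly in $\gamma$ we
have $|\nabla^km|\lesssim|\xi|^{-k}\min(|\xi|,|\xi|^{-1})$. A dyadic decomposition
shows that the kernel of $m(D)$ is bounded in $L^1$, so
\begin{equation}\label{Z2}
\|\jb D^{-2}\Box Z\|_{L^1}\lesssim1 .
\end{equation}
Finally,
$m(\xi)\jb{\beta\xi}^{1/2}\le\min(\gamma,\jb\xi^{-1/2})\le\min(\gamma^{1/2},\jb\xi^{-1/2})$.
By Corollary \ref{cor},
\[
\|\Box Z\|_{(Y^2)'}\le\gamma^{1/2}\|\rho_1\|+\|\rho_2\|_{H^{-1/2}}
\lesssim\beta^{1/2}+\|\rho_2\|_{H^{-1/2}} .
\]
By (\ref{Z1}) also $\|\Delta Z\|_{(Y^2)'}\lesssim\beta^{1/2}$. As
$W_t=\beta(\Delta Z+\Box Z)$ and $|J|\le\beta^{-2}$, we conclude that
\begin{equation}\label{Z3}
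\|W_t\|_{L^2(J,(Y^2)')}\lesssim\beta\big(\beta^{-1/2}+\beta^{-1/16}\big)
\lesssim\beta^{1/2}.
\end{equation}

\medskip\noindent
\emph{Case 1.}
After multiplying the factors by a cutoff, we may expand $b$ with factors in
$\cS_c$. By (\ref{Z1}) and (\ref{Z2}), the wave $z=\beta^{-1/4}Z$ satisfies
\[
\|\partial z\|_{Y^{-1}}\le C\beta^{1/4},\qquad
\|\jb D^{-2}\Box z\|_{L^1}\lesssim\beta^{-1/4}.
\]
Thus (\ref{adm}) holds if $N_0$ is large. Since $W=\beta^{1/4}\partial_0z$, the
estimate (\ref{LS2}) gives (\ref{claim}).

\medskip\noindent
\emph{Cases 2 and 3.}
Now $|\lambda-\lambda'|\gtrsim1$ on the support of $b$. By (\ref{tt}), $b$ is a
rapidly convergent sum of terms $i(\tau-\tau')\overline{\phi(\tau)}\psi(\tau')$
with $\phi\in\cS_+$ and $\psi\in\cS$. In Case 2 we can also take $\psi\in\cS_+$.
For one such term, the equation $iu_t=\cH u$ gives
\begin{align*}
\Lambda(b;W)={}&\frac d{dt}\big(W\psi(\cH)u,\phi(\cH)u\big)
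-\big(W_t\psi(\cH)u,\phi(\cH)u\big)\\
&-\big(W\psi^{[1]}\{n_t\}u,\phi(\cH)u\big)
-\big(W\psi(\cH)u,\phi^{[1]}\{n_t\}u\big).
\end{align*}
We integrate over $J$ and use (\ref{prod}). By (\ref{Z1}),
$\|W\|_{(Y^2)'}\le\|W\|_{(Y^1)'}\lesssim\beta^{1/2}$, so the boundary terms are
$O(\beta^{1/2})$. By (\ref{Z3}) and Corollary \ref{cor}, the second term
contributes
\[
\lesssim\int_J\|W_t\|_{(Y^2)'}[\phi(\cH)u]_\infty\,dt\lesssim\beta^{1/2-1/16}.
\]
By (\ref{c3}), the functions $\psi^{[1]}\{n_t\}u$ and $\phi^{[1]}\{n_t\}u$ are
$O(\beta)$ in $Y^1$. Hence the third term contributes
\[
\lesssim\int_J\beta\|W\|_{(Y^1)'}[\phi(\cH)u]_\infty\,dt
\lesssim\beta^{3/2}|J|^{1/2}\|\mu\|_{L^2(J)}\lesssim\beta^{1/2-1/16}.
\]
In Case 2 the fourth term is estimated in the same way. In Case 3 we have $M=N$
and $\gamma=\beta$, and therefore the better bound
$\|W\|_{(Y^1)'}=\beta\|\partial_0n\|_{Y^{-1}}\le\beta$. The fourth term then
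contributes
\[
\lesssim\int_J\beta^2[\psi(\cH)u]_\infty\,dt
\lesssim\int_J\beta^2\Big(\frac{N_0}N+\mu\Big)dt
\lesssim\frac{TN_0}N+\beta^{15/16}.
\]
This proves (\ref{claim}), and hence (\ref{AC1}).

Finally, (\ref{c3}) gives $|\Lambda(f^{[1]};n_t)|\lesssim\beta$ at scale $N$. By
(\ref{dS}), the quantity $(f_N(\cH)u,u)$ thus changes by
$\lesssim N^2\beta|J|=TN^3$. Together with (\ref{AC1}) this yields (\ref{AC2}).
\qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
By time reversal it suffices to consider $t\ge0$. Put
\[
c_0=1-\frac{\|u_0\|^2}{\|Q\|^2}>0,\qquad
\delta=\frac{c_0\eps^2}{16},\qquad
T_0=\min\Big(1,\frac\delta{2C_1}\Big).
\]
These numbers depend only on the mass. Let $N_j=2^jN_0$. By (\ref{mono}) and
(\ref{oN}) we can choose $N_0$ so large that Propositions \ref{low} and \ref{AC}
apply and, for all $j\ge0$,
\[
\|I_{N_0}n_+(0)\|<\eps N_0,\qquad E_{N_j}(0)\le\delta N_j^2,\qquad
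C_1(j+1)N_j^{-1/8}\le\delta .
\]
We show by induction on $j$ that the solution exists on $[jT_0,(j+1)T_0]$ and
satisfies there
\begin{equation}\label{ind}
\|I_{N_j}n_+(t)\|<\eps N_j .
\end{equation}
At $t=jT_0$ this holds by the choice of $N_0$ if $j=0$, and by the previous step
and (\ref{mono}) if $j\ge1$. Suppose that $t\le(j+1)T_0$, $t<T^*$, and
$\|I_{N_j}n_+\|\le\eps N_j$ on $[jT_0,t]$. For $0\le i\le j$ we apply (\ref{AC1})
on $[iT_0,(i+1)T_0]\cap[0,t]$, with $(N_i,N_j)$ in place of $(N_0,N)$. This gives
\[
E_{N_j}(t)\le\delta N_j^2+C_1\sum_{i=0}^j\big(T_0N_iN_j+N_j^{15/8}\big)
\le3\delta N_j^2 .
\]
By Proposition \ref{low} and mass conservation,
\[
\|I_{N_j}n_+(t)\|^2\le\frac{8\delta}{c_0}N_j^2=\frac12\eps^2N_j^2 .
\]
By continuity, (\ref{ind}) therefore persists on $[jT_0,(j+1)T_0]$ as long as the
solution exists. It bounds $\|n_+\|_{H^{-1/2}}$, so $T^*>(j+1)T_0$ by
(\ref{alt}). This completes the induction. Hence $T^*=\infty$ and
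\[
\|n_+(t)\|_{H^{-1/2}}\le N_0\,2^{t/T_0}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\delta>0$, and let $A$ be given by Proposition \ref{low}. Fix
$t_0\in[0,T^*)$ with $T^*-t_0\le\min(1,\delta/C_1)$. For large $N$ we have
\[
\|I_Nn_+(t_0)\|<\tfrac12\eps N,\qquad E_N(t_0)\le\delta N^2,\qquad
C_1N^{-1/8}\le\delta .
\]
By (\ref{alt}) and (\ref{mono}) there are first times $t_N<t_N'$ in $(t_0,T^*)$
at which $\|I_Nn_+\|$ equals $\frac12\eps N$ and $\eps N$, respectively. By
Dini's theorem the convergence in (\ref{mono}) is uniform on compact
subintervals of $[0,T^*)$. Hence $t_N\to T^*$.

The estimate (\ref{AC1}) with $N_0=N$ gives $E_N(t_N)\le3\delta N^2$. By
Proposition \ref{low},
\begin{equation}\label{conc}
\int_{|x|\le A/N}|u(t_N)|^2dx\ge\Big(1-\frac{32\delta}{\eps^2}\Big)\|Q\|^2 .
\end{equation}
On the other hand, (\ref{AC2}) on $[t_N,t_N']$ gives
\[
\tfrac34\eps^2N^2\le C_1\big((T^*-t_N)N^3+N^{15/8}\big).
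\]
Thus $1/N\le2C_1\eps^{-2}(T^*-t_N)$ for large $N$. The disc in (\ref{conc}) is
therefore contained in $\{|x|\le A'(T^*-t_N)\}$, where $A'=2C_1\eps^{-2}A$ does
not depend on $N$. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
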